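\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Al}{\mathfrak A}
\newcommand{\Jl}{\mathfrak J}
\newcommand{\K}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On the edge universality of trapped lattice fermions\\ with attractive interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the ground state of the one-dimensional attractive Hubbard model in a
slowly varying trap, at fixed chemical potential. We prove that near the edge of the
cloud the particles form bound pairs whose positions converge to the Airy point
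process. In particular, the last particle obeys the GUE Tracy--Widom law. The result
holds for every strength of the attraction and every real, irreducible hopping of
finite range. The proof uses neither integrability nor an expansion in the coupling.
\end{abstract}

\section{Introduction}

Free fermions in the ground state of a harmonic trap are distributed as the
eigenvalues of the Gaussian Unitary Ensemble. Near the edge of the cloud they
converge to the determinantal process with the kernel
\begin{equation}
\K(s,s')=\int_0^\infty \mathrm{Ai}(s+u)\,\mathrm{Ai}(s'+u)\,du ,  \label{airy}
\end{equation}
and the last particle has the limiting distribution
$F_2(s)=\det(1-\K)_{L^2(s,\infty)}$ of Tracy and Widom \cite{TW}. For free fermions
this limit does not depend on the shape of the trap. See \cite{Ei,DLMS} for the
physical picture and \cite{Bo,DL} for proofs.

It is natural to ask whether the limit survives a short-range interaction, which
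destroys the determinantal structure. St\'ephan \cite{St} argued, heuristically and
numerically, that it generically does, because the gas is dilute at the edge and its
particles become effectively free there.

For an attractive gas, the particles cannot become free. In one dimension an
arbitrarily weak attraction binds two particles of opposite spin, however low the
density. The pairs are composite bosons, and a priori they could bind into larger
clusters or pass through each other. For the homogeneous integrable models, the Bethe
ansatz \cite{LW,FRZ} indicates that dilute pairs behave as impenetrable bosons, whose
positions are those of free fermions \cite{Gi}. But a trap, or a hopping beyond nearest
neighbors, removes this solution. Rigorous results on dilute one-dimensional gases, such
as \cite{ARS}, concern the energy for repulsive interactions. We know of no earlier
proof of edge universality for a trapped gas with bound states.

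In this paper we give such a proof for the Hamiltonian
\begin{equation}
H_L=\sum_{x,y,\sigma}\varepsilon_{x-y}\,c^*_{x\sigma}c_{y\sigma}
+\sum_x V(x/L)\,n_x-U\sum_x n_{x+}n_{x-},\qquad U>0,  \label{H}
\end{equation}
in the limit $L\to\infty$. Here $x,y\in\Z$, $\sigma=\pm$ is the spin, $c_{x\sigma}$
are fermionic annihilation operators, $n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}$ and
$n_x=n_{x+}+n_{x-}$. The operator acts on the whole Fock space, and the chemical
potential is included in $V$. The data $\varepsilon,U,V$ do not depend on $L$, so no
diluteness is assumed in the bulk.

The proof has three parts. First, we write the homogeneous Hamiltonian at the pair
threshold as a sum of squares of almost local operators. This identity is related to
Lieb's spin reflection positivity \cite{Li} and to the known sum of squares for flat
bands \cite{TPTH}. The weight $1/\cosh$ in it is borrowed from the theory of
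noncommutative Dirichlet forms \cite{Pa}. Second, we show that these squares control
every almost local operator that annihilates the vacuum and the pair at rest. This
gives a local exclusion inequality, in the sense of \cite{LS}, and a priori bounds at
the edge. Third, we construct a Jordan--Wigner field for the pairs, whose equation of
motion closes in the limit. As in \cite{PS}, the kernel (\ref{airy}) is then obtained
from the limiting Airy differential operator, without asymptotics of eigenfunctions.

\section{Main Result}

We impose two conditions.

\medskip\noindent\textbf{Condition C1.} \textit{The sequence $\varepsilon_x$ is real
and even, it vanishes for $|x|>r_0$, and its support generates the group $\Z$.}

\medskip
We identify a convolution operator with its symbol, so that
$\varepsilon(p)=\sum_x\varepsilon_xe^{ipx}$. There is a unique
$\mu_0<\min_p\varepsilon(p)$ such that
\begin{equation}
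\frac1{2\pi}\int_{-\pi}^{\pi}\frac{dp}{\varepsilon(p)-\mu_0}=\frac2U ,  \label{gap}
\end{equation}
because the integral increases from $0$ to $\infty$ on this range. Put
$h=\varepsilon-\mu_0$ and $\alpha=h^{-1}$. Then (\ref{gap}) says that
$\alpha_{xx}=2/U$. All complex powers of $\alpha$ are symmetric matrices whose entries
decay exponentially away from the diagonal.

\medskip\noindent\textbf{Condition C2.} \textit{The function $V$ is continuous and
polynomially bounded, and $V(u)\to\infty$ as $|u|\to\infty$. The set
$\{V\le\mu_0\}$ is not empty. Near its largest point $a$ the function $V$ is $C^1$,
and $V'(a)>0$.}

\medskip
Define
\begin{equation}
Z=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{dp}{h(p)^2},\qquad
D=\frac1{4\pi Z}\int_{-\pi}^{\pi}\frac{h'(p)^2}{h(p)^3}\,dp,\qquad
\ell=\Big(\frac{DL}{2V'(a)}\Big)^{1/3}.  \label{ell}
\end{equation}
Let $H_0$ be the operator (\ref{H}) with $V$ replaced by the constant $-\mu_0$ and
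the same hopping. Thus its one-particle part is $h$. To make the edge of the cloud
lie at $aL$, we fix the additive constant in (\ref{H}) from now on by subtracting the
chemical potential $2\mu_0$ from $V$. The operator that we study is therefore
\begin{equation}
H_L=H_0+\sum_x\big(V(x/L)-\mu_0\big)n_x,\qquad
H_0=\sum_{x,y,\sigma}h_{xy}c^*_{x\sigma}c_{y\sigma}-U\sum_xn_{x+}n_{x-}.  \label{HL}
\end{equation}
Since $V$ is arbitrary, this normalization entails no loss of generality.

The role of $\mu_0$ is explained by the following identity. Write
$c_\sigma(f)=\sum_x\overline{f(x)}c_{x\sigma}$, and for $t\in\R$ set
\begin{gather*}
u_x^t=\alpha^{1/2+it}\delta_x,\qquad w_x^t=\alpha^{-1/2+it}\delta_x,\qquad
d^+_{x\sigma}=c_\sigma^*(u_x^{\sigma t}),\qquad d_{x\sigma}=c_\sigma(w_x^{\sigma t}),\\
\nu_{x\sigma}=d^+_{x\sigma}d_{x\sigma},\qquad T_x(t)=\nu_{x+}-\nu_{x-},\qquad
W_{x\sigma}(t)=c_\sigma(u_x^{\sigma t})\,c_\sigma(w_x^{\sigma t}).
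\end{gather*}
Since $\la w^t_x,u^t_y\ra=\delta_{xy}$, the operators $d,d^+$ satisfy the canonical
anticommutation relations, although they are not adjoint to each other.

\begin{proposition}\label{p:sos}
As forms on vectors with a bounded number of particles,
\begin{equation}
H_0=\sum_xQ_x,\qquad
Q_x=\frac U2\int_\R\Big(T_x(t)^*T_x(t)+\sum_\sigma W_{x\sigma}(t)^*W_{x\sigma}(t)\Big)
\frac{dt}{\cosh\pi t}.  \label{sos}
\end{equation}
\end{proposition}

We have $H_L\ge\sum_x(V(x/L)-C)n_x$. Hence $H_L$ has discrete spectrum, and its ground
states have a bounded number of particles for each $L$. Let $\Psi=\Psi_L$ be any
normalized ground state and $E_L$ its energy. We write $\Prob$ and $\E$ for the joint
distribution of the $n_{x\sigma}$ in the state $\Psi$, and put $s_x=(x-aL)/\ell$.

\begin{theorem}\label{t:main}
Let $U>0$ and assume C1 and C2. Then the following holds as $L\to\infty$.

(i) If $s_x\to s$, then $\ell\,\E\,n_{x\sigma}\to\K(s,s)$ for $\sigma=\pm$.

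(ii) For all continuous, compactly supported functions $\varphi_\pm\ge0$,
\begin{equation}
\E\exp\Big\{-\sum_{x,\sigma}\varphi_\sigma(s_x)n_{x\sigma}\Big\}\longrightarrow
\det\big(1-(1-e^{-\varphi_+-\varphi_-})\K\big).  \label{laplace}
\end{equation}
That is, the two spin species converge jointly to one and the same realization of the
Airy point process.

(iii) $\limsup_L\E\sum_{s_x\ge M}n_x\le C/M$ for $M\ge1$.
\end{theorem}

Assertion (ii) gives the convergence of the hole probabilities of bounded intervals,
and (iii) extends it to half-lines. We obtain

\begin{corollary}
The position $x_{\max}$ of the rightmost particle satisfies
\[
\lim_{L\to\infty}\Prob\{x_{\max}\le aL+s\ell\}=F_2(s),\qquad s\in\R .
\]
\end{corollary}

\noindent\textit{Remarks.} 1) For the usual Hubbard chain, $\varepsilon(p)=-2\cos p$,
one finds
\[
\mu_0=-\tfrac12\sqrt{16+U^2},\qquad
\ell=\Big(\frac{L}{V'(a)\sqrt{16+U^2}}\Big)^{1/3}.
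\]
At $U=0$ the two species are independent, and the limit is $F_2^2$ on the scale
$(L/V'(a))^{1/3}$. Thus any attraction changes both the law and the scale.

2) The band $\varepsilon(p)$ may have several minima, or degenerate ones. For $U>0$
this does not affect the limiting process.

3) The left edge is obtained by reflection. We do not treat a prescribed number of
particles or a positive temperature.

\section{Proof of the Main Result}

The lemmas of this section are proved in Section 4. The letters $C,c$ denote positive
constants independent of $L$, and $\la x\ra=1+|x|$. We move the origin to the site
$\lfloor aL\rfloor$ and write $H_L=H_0+\sum_xv_xn_x$. Condition C2 gives, for fixed
$M\ge1$ and large $L$,
\begin{gather}
2\ell^2v_x=Dx/\ell+o(1),\qquad |v_y-v_x|\le CL^{-1}\la y-x\ra^C
\qquad(|x|\le M\ell,\ y\in\Z),  \label{v1}\\
v_x>0\ \ (x\ge1),\qquad \ell^2v_x\ge cM\ \ (x\ge M\ell),\qquad
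\ell^2v_x\ge-C\la x/\ell\ra\ \ (x\in\Z).  \label{v2}
\end{gather}
The constants in (\ref{v2}) do not depend on $M$.

Let $\Al_r$ be the algebra generated by the $c_{x\sigma},c^*_{x\sigma}$ with
$|x|\le r$. Let $\Al$ be the $*$-algebra of \emph{almost local} operators, for which
all the norms
\[
\|O\|_k=\|O\|+\sup_{r\ge0}\,(1+r)^k\,\mathrm{dist}(O,\Al_r)
\]
are finite. The translate of an operator $O$ by $x$ is denoted by $O_x$. A family
$X^y\in\Al$ is \emph{rapidly decreasing} if $\|X^y\|_k=O(\la y\ra^{-j})$ for all $k,j$.
The norms $\|T_0(t)\|_k$ and $\|W_{0\sigma}(t)\|_k$ grow at most polynomially in $t$,
so $Q_0\in\Al$. Set
\[
e_x(\Phi)=\la\Phi,Q_x\Phi\ra,\qquad
\bar e_x(\Phi)=\sum_y\la x-y\ra^{-10}e_y(\Phi).
\]
Note that $0\le e_x(\Phi)\le C\|\Phi\|^2$.

Let $\Omega$ be the vacuum. The pair at rest is the non-normalizable vector
\[
\xi=\sum_{x,y}\alpha_{xy}c^*_{x+}c^*_{y-}\Omega=\sum_y\xi_y,\qquad
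\xi_y=c_+^*(u^0_y)c_-^*(u^0_y)\Omega .
\]
If $O\in\Al$ and $O\Omega=0$, we define $O\xi=\sum_yO\xi_y$. The series converges
rapidly by part (i) of the next lemma. Let
\[
\Jl=\{O\in\Al:\ O\Omega=0,\ O\xi=0\}.
\]

\begin{lemma}\label{l:ideal}
(i) If $O\in\Al$ and $O\Omega=0$, then $O=\sum_{y,\sigma}X^{y\sigma}c_{y\sigma}$, where
$\|X^{y\sigma}\|_k\le C_{kj}\la y\ra^{-j}\|O\|_{k+j+1}$ for all $k,j\ge1$.

(ii) There is a $k$ such that $\|O_x\Phi\|^2\le C\|O\|_k^2\,\bar e_x(\Phi)$ for all
$O\in\Jl$, all $x$ and all vectors $\Phi$.
\end{lemma}

Put $b_x=c_{x-}c_{x+}$. Since
$c_{x\sigma}\xi=\sigma c^*_{-\sigma}(\alpha\delta_x)\Omega$ and $b_x\xi=(2/U)\Omega$,
the set $\Jl$ contains
\begin{equation}
b_{x+1}-b_x,\qquad
R_{x\sigma}=c_{x\sigma}-\tfrac{\sigma U}2\,c^*_{-\sigma}(\alpha\delta_x)b_x .  \label{R}
\end{equation}
It contains every $O\in\Al$ that lowers the number of particles by three. Moreover,
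$\xi=\sum_yd^+_{y+}d^+_{y-}\Omega$ for every $t$, so $\Jl$ also contains $T_x(t)$ and
$W_{x\sigma}(t)$.

A family of vectors $\Phi=\Phi_L$, each with a bounded number of particles, is called
\emph{tame} if $\|\Phi\|\le C$ and, for every $M$,
\[
\sum_{|x|\le M\ell}\big(\ell^2e_x(\Phi)+\la\Phi,n_x\Phi\ra\big)\le C_M .
\]
For tame $\Phi$, Lemma \ref{l:ideal} gives, with some fixed $k$,
\begin{align}
\sum_{|x|\le M\ell}\|O_x\Phi\|^2&\le C_M\|O\|_k^2 &&\text{if }O\Omega=0,  \label{T1}\\
\sum_{|x|\le M\ell}\|O_x\Phi\|^2&\le C_M\ell^{-2}\|O\|_k^2 &&\text{if }O\in\Jl .  \label{T2}
\end{align}
For an interval $I$ of $\Z$ write $n_{I\sigma}=\sum_{x\in I}n_{x\sigma}$ and
$n_I=n_{I+}+n_{I-}$.

\begin{lemma}\label{l:apriori}
The ground states $\Psi$ form a tame family. Besides,
\begin{equation}
\ell^2\sum_{x\ge1}v_x\,\E\,n_x\le C,\qquad
\E\,(n_{I\sigma}-1)_+\le C|I|^2\sum_{x\in I}\bar e_x(\Psi).  \label{excl}
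\end{equation}
\end{lemma}

Assertion (iii) of the theorem follows from this and (\ref{v2}).

We now introduce the pair field. Let $S_x=\prod_{y>x}(1-2n_{y+})$ and $S=S_0$. Denote
by $\Gamma(g)$ the operator that acts as $g$ on each particle. Define
\begin{equation}
B_x^*=Z^{-1/2}\,\Gamma(\alpha^{1/2})\,b_x^*S_x\,\Gamma(\alpha^{-1/2}),\qquad
B^*(f)=\ell^{-1/2}\sum_xf(x/\ell)B_x^*,  \label{B}
\end{equation}
and let $B_x$ and $B(f)$ be the adjoints. The operators $b_x^*S_x$ anticommute with
each other, hence so do the $B_x^*$. Also $B_x^*\Omega=Z^{-1/2}\xi_x$ and
$\la\xi_x,\xi_y\ra=\alpha_{xy}^2$, with $\sum_y\alpha_{xy}^2=Z$. Therefore
\begin{equation}
B_x\Omega=0,\qquad B_x\xi=Z^{1/2}\Omega .  \label{Bxi}
\end{equation}
Since $S$ is unitary, (\ref{T1}) and (\ref{T2}) hold with $SO$ in place of $O$ on the
left.

\begin{lemma}\label{l:car}
We have $B_0,B_0^*\in S\Al$ and $\|B(f)\|^2\le C\ell^{-1}\sum_x|f(x/\ell)|^2$. If
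$f,g\in C_0^\infty(\R)$ and $\Phi$ is tame, then $B(f)\Phi$ and $B^*(f)\Phi$ are tame,
and
\begin{equation}
\big\|\big(\{B(f),B^*(g)\}-\la f,g\ra\big)\Phi\big\|\to0 .  \label{car}
\end{equation}
\end{lemma}

Consider the operator $A=-d^2/ds^2+s$ in $L^2(\R)$. It is essentially self-adjoint on
$C_0^\infty(\R)$, and its spectrum is absolutely continuous. The function
$\mathrm{Ai}(s+u)$ is its normalized generalized eigenfunction with eigenvalue $-u$.
Thus $\K$ is the spectral projection of $A$ onto $(-\infty,0]$.

\begin{lemma}\label{l:comm}
If $f\in C_0^\infty(\R)$ and $\Phi,\Phi'$ are tame, then
\[
\ell^2\la\Phi,[H_L,B^*(f)]\Phi'\ra=D\,\la\Phi,B^*(Af)\Phi'\ra+o(1).
\]
\end{lemma}

We deduce assertions (i) and (ii) in three steps.

\medskip\noindent\textit{Step 1. The limit of the pair field.}
By the norm bound of Lemma \ref{l:car} and a diagonal argument, every sequence
$L\to\infty$ has a subsequence along which the expectations in $\Psi$ of all products
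of the $B(f)$ and $B^*(f)$, $f\in C_0^\infty(\R)$, converge. These products preserve
tameness. Hence (\ref{car}) and $\{B(f),B(g)\}=0$ show that the limits define a state
$\omega$ on the algebra of canonical anticommutation relations over $L^2(\R)$. Denote
its generators by $\psi(f),\psi^*(f)$, and define $0\le\gamma\le1$ by
$\omega(\psi^*(g)\psi(f))=\la f,\gamma g\ra$.

Since $\Psi$ is a ground state,
\[
\la B^*(f)\Psi,[H_L,B^*(f)]\Psi\ra\ge0,\qquad
\la\Psi,[H_L,B^*(f)]B(f)\Psi\ra\le0 .
\]
By Lemma \ref{l:comm} these inequalities become
\begin{equation}
\la f,(1-\gamma)Af\ra\ge0,\qquad \la f,\gamma Af\ra\le0 .  \label{gs}
\end{equation}
They extend by closure to the domain of $A$.

We conclude by the standard argument for ground states of free fermions \cite{BR}.
The form $\la f,\gamma Af\ra$ is real, so polarization gives
$\la f,\gamma Ag\ra=\la Af,\gamma g\ra$. Hence $\gamma$ commutes with $A$ and with its
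spectral projections. Then (\ref{gs}) forces $\gamma=0$ on the positive spectral
subspace and $\gamma=1$ on the negative one. So $\gamma=\K$.

In the representation given by $\omega$, the cyclic vector is therefore annihilated by
all $\psi((1-\K)f)$ and all $\psi^*(\K f)$. This yields Wick's rule. In particular, for
orthonormal $f_1,\dots,f_m\in C_0^\infty(\R)$,
\begin{equation}
\Big\la\Psi,\prod_{j=1}^mB^*(f_j)B(f_j)\Psi\Big\ra\longrightarrow
\det\{\la f_i,\K f_j\ra\}_{i,j=1}^m .  \label{wick}
\end{equation}
The limit does not depend on the subsequence, so (\ref{wick}) holds as $L\to\infty$.

\medskip\noindent\textit{Step 2. The density.}
By (\ref{Bxi}), the operators $B_1-B_0$ and $B_0-\frac U2Z^{1/2}Sb_0$ belong to $S\Jl$.
Also $c_{-\sigma}(\alpha\delta_0)b_0\in\Jl$, and
\[
\|c^*_{-\sigma}(\alpha\delta_x)b_x\Psi\|^2
=Z\|b_x\Psi\|^2-\|c_{-\sigma}(\alpha\delta_x)b_x\Psi\|^2 .
\]
Using (\ref{R}) and (\ref{T2}), we get for $|x|,|y|\le M\ell$
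\begin{gather*}
\|c_{x\sigma}\Psi\|=\tfrac U2Z^{1/2}\|b_x\Psi\|+O(\ell^{-1})
=\|B_x\Psi\|+O(\ell^{-1}),\\
\ell^{1/2}\|(B_x-B_y)\Psi\|\le C_M(|x-y|/\ell)^{1/2}.
\end{gather*}
Let $x/\ell\to s$. Take a smooth $f\ge0$ with integral $1$, supported within distance
$\delta$ of $s$. The second bound gives
\[
B(f)\Psi=(1+o(1))\,\ell^{1/2}B_x\Psi+O(\delta^{1/2}).
\]
By Step 1, $\|B(f)\Psi\|^2\to\la f,\K f\ra$, and this tends to $\K(s,s)$ as
$\delta\to0$. This proves (i). It also shows that $\E\,n_x\le C_M/\ell$ for
$|x|\le M\ell$.

\medskip\noindent\textit{Step 3. The point process.}
Let $\varphi_\pm$ be supported in $(-M,M)$. Divide $[-M,M)$ into intervals $\Delta_j$
of length $\delta$ with centers $z_j$. Put $I_j=\ell\Delta_j\cap\Z$, and let $p_j$ be
the projection onto $n_{I_j}\ge1$.

By (\ref{excl}), the probability that some $I_j$ contains two particles of the same
spin is at most $C_M\delta^2$. Next, let $P$ be the projection onto $n_{I_j,-\sigma}=0$.
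Then $\|Pc^*_{-\sigma}(\alpha\delta_x)\|\le Ce^{-c\,\mathrm{dist}(x,I_j^c)}$. By
(\ref{R}), (\ref{T2}) and $\|b_x\Psi\|^2\le C_M/\ell$,
\begin{equation}
\Prob\{n_{I_j\sigma}\ge1,\ n_{I_j,-\sigma}=0\}
\le\sum_{x\in I_j}\|Pc_{x\sigma}\Psi\|^2=O(\ell^{-1}).  \label{paired}
\end{equation}
So, outside an event of probability $O(\delta^2)+o(1)$, each $I_j$ is empty or contains
exactly one particle of each spin. Consequently, if $L\to\infty$ and then $\delta\to0$,
the left side of (\ref{laplace}) differs by a vanishing amount from
\begin{equation}
\E\prod_j(1-\theta_jp_j),\qquad \theta_j=1-e^{-\varphi_+(z_j)-\varphi_-(z_j)}.  \label{prod}
\end{equation}
By (\ref{paired}) and (i), we also have $\limsup_L\E\,p_j\le\int_{\Delta_j}\K(s,s)\,ds$.

Choose smooth $f_j\ge0$ supported in the interior of $\Delta_j$, with $\|f_j\|=1$ and
$\int f_j\ge(1-\delta)\delta^{1/2}$. Then
\begin{equation}
\la f_i,\K f_j\ra=\delta\,\K(z_i,z_j)+O(\delta^2).  \label{riem}
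\end{equation}
In the definition of $B(f_j)$, replace $SB_0$ by an approximant in $\Al_{\sqrt\ell}$
that also removes one particle of each spin. The resulting operator $\widehat B_j$
differs from $B(f_j)$ by $o(1)$ in norm. The operator $q_j=\widehat B_j^*\widehat B_j$
is supported in $I_j$, because the strings cancel outside $I_j$. It conserves the
number of particles and vanishes when $I_j$ is empty. Hence all the $p_j$ and $q_j$
commute, and they have a joint distribution in the state $\Psi$.

By (\ref{car}), $(q_j^2-q_j)\Psi\to0$. So in any limit point of these distributions all
the variables take values in $\{0,1\}$, and $q_j\le p_j$. The moments of the $q_j$ are
given by (\ref{wick}). The probability that $p_j\ne q_j$ for some $j$ is thus at most
\[
\int_{-M}^M\K(s,s)\,ds-\sum_j\la f_j,\K f_j\ra=O(\delta).
\]
Therefore every limit point of (\ref{prod}) equals
$\det\{\delta_{ij}-\theta_i\la f_i,\K f_j\ra\}+O(\delta)$. By (\ref{riem}), the
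expansion of this determinant in principal minors converges termwise to the Fredholm
series in (\ref{laplace}) as $\delta\to0$. Hadamard's inequality provides a summable
majorant. This proves (ii), and with it Theorem \ref{t:main}.

\section{Auxiliary results}

\noindent\textit{Proof of Proposition \ref{p:sos}.}
Since $\|u_x^t\|^2=\alpha_{xx}=2/U$, the anticommutation relations give
\[
\nu_{x\sigma}^*\nu_{x\sigma}+W_{x\sigma}^*W_{x\sigma}
=\frac2U\,c^*_\sigma(w_x^{\sigma t})c_\sigma(w_x^{\sigma t}).
\]
We have $\sum_x|w^t_x\ra\la w^t_x|=h$ and $\int dt/\cosh\pi t=1$. So these terms produce
the one-particle part of $H_0$.

It remains to compute the cross terms $\nu_{x+}^*\nu_{x-}+\nu_{x-}^*\nu_{x+}$ of
$T_x^*T_x$, which enter with a minus sign. In the momentum representation, the
one-particle kernel of $\nu_{x\sigma}$ is that of $n_{x\sigma}$ multiplied by
$e^{(1/2+i\sigma t)\lambda_\sigma}$, where
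$\lambda_\sigma=\log\alpha(p_\sigma)-\log\alpha(p'_\sigma)$. For $\nu_{x\sigma}^*$ the
factor is $e^{(-1/2+i\sigma t)\lambda_\sigma}$. Hence the kernel of the cross terms is
that of $n_{x+}n_{x-}$ multiplied by
\[
2e^{it\lambda}\cosh(\lambda/2),\qquad \lambda=\lambda_+-\lambda_- .
\]
Since $\int e^{it\lambda}dt/\cosh\pi t=1/\cosh(\lambda/2)$, they integrate to
$2n_{x+}n_{x-}$. This gives (\ref{sos}).

\medskip\noindent\textit{Proof of Lemma \ref{l:ideal}.}
(i) Let $O^{(r)}$ be a best approximant of $O$ in $\Al_r$, and let $P_r$ be the
projection onto the states with no particles in $[-r,r]$. Then
\[
\|O^{(r)}P_r\|=\|O^{(r)}\Omega\|\le\|O-O^{(r)}\|.
\]
So $O^{(r)}(1-P_r)$ approximates $O$ with at most twice the error. Taking successive
differences, we write $O=\sum_{r\ge0}\Delta_r$, where
\[
\Delta_r\in\Al_r,\qquad \Delta_rP_r=0,\qquad \|\Delta_r\|\le C_k\la r\ra^{-k}\|O\|_k .
\]
Order the modes $(y,\sigma)$ with $|y|\le r$, and let $\Pi^r_{y\sigma}$ project onto
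the states in which all modes preceding $(y,\sigma)$ are empty. Then
$1-P_r=\sum\Pi^r_{y\sigma}c^*_{y\sigma}c_{y\sigma}$. We can therefore take
$X^{y\sigma}=\sum_{r\ge|y|}\Delta_r\Pi^r_{y\sigma}c^*_{y\sigma}$.

(ii) Let $t\in[0,\tau]$ and $t'\in[2\tau,3\tau]$, where $\tau>0$ is chosen below. The
operators $d,d^+,\nu$ are taken at the parameter $t$. Call an operator $X$
\emph{controlled} if, uniformly in $t,t'$, it is bounded and
\[
\|X\Phi\|\le C\sum_{|y|\le C}\Big(\|T_y(t)\Phi\|+\|T_y(t')\Phi\|
+\sum_\sigma\|W_{y\sigma}(t)\Phi\|\Big).
\]
Controlled operators form a left ideal. In particular, the commutator of two of them is
controlled. Put $g_y=d_{y-}d_{y+}$. We first show that
\begin{equation}
F_{y\sigma}=d_{y\sigma}-\sigma d^+_{y,-\sigma}g_y\qquad\text{and}\qquad g_{y+1}-g_y
\label{Fg}
\end{equation}
are controlled. For the first operator this is clear, since
$F_{y\sigma}=\sigma d_{y\sigma}T_y(t)$.

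For the second, introduce $T_{yz}=d^+_{y+}d_{z+}-d^+_{z-}d_{y-}$. Then $T_{yy}=T_y(t)$
and
\[
[T_{xy},T_{zw}]=\delta_{yz}T_{xw}-\delta_{xw}T_{zy},\qquad
T_0(t')=\sum_{y,z}\beta_y\overline{\beta_z}\,T_{yz},
\]
where $\beta=\alpha^{i(t'-t)}\delta_0$. The operator $T_{yz}$ is an eigenvector of
$\mathrm{ad}_x=[T_{xx},\cdot\,]$ with eigenvalue $\delta_{xy}-\delta_{xz}$. So for
$y\ne0$ the operator
\[
\tfrac14(\mathrm{ad}_y^2+\mathrm{ad}_y)(\mathrm{ad}_0^2-\mathrm{ad}_0)\,T_0(t')
=\beta_y\overline{\beta_0}\,T_{y0}
\]
is controlled. Here $\beta_0=1+O(\tau)$ and
$\beta_y=i(t'-t)(\log\alpha)_{y0}+O(\tau^2)$.

The $y\neq0$ with $(\log\alpha)_{y0}\ne0$ generate $\Z$. Otherwise $\varepsilon(p)$
would have a period smaller than $2\pi$, contrary to C1. Fix a finite symmetric
generating set of such $y$, and take $\tau$ so small that $|\beta_y\beta_0|\ge c\tau$
on it. Then $T_{x+y,x}$ is controlled for these $y$ and every fixed $x$. Taking
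commutators along a self-avoiding path, we find that every fixed $T_{xz}$ is
controlled.

Next, $W_{0\sigma}(t)=\sum_z\alpha_{z0}d_{z\sigma}d_{0\sigma}$. Choose $z\ne0$ with
$\alpha_{z0}\ne0$. The commutator with $T_{zz}$ shows that $d_{z\sigma}d_{0\sigma}$ is
controlled. If $z\ne1$, we take one more commutator, with $T_{z1}$ for $\sigma=+$ and
with $T_{1z}$ for $\sigma=-$. It follows that $d_{1\sigma}d_{0\sigma}$ is controlled.
Hence so are $\nu_{1+}g_0$ and $\nu_{0-}g_1$. The identity
\[
d_{0-}d_{1+}T_{10}=(1-\nu_{1+})g_0-(1-\nu_{0-})g_1
\]
now shows that $g_1-g_0$ is controlled.

Let $O\in\Jl$. Each $c_{y\sigma}$ is a combination of the $d_{z\sigma}$ with
exponentially decaying coefficients. So by (i), $O=\sum X^{y\sigma}d_{y\sigma}$ with a
new rapidly decreasing family $X^{y\sigma}$. Thus
\[
O=\sum_{y,\sigma}X^{y\sigma}\big(F_{y\sigma}+\sigma d^+_{y,-\sigma}(g_y-g_0)\big)+O'g_0,
\qquad O'=\sum_{y,\sigma}\sigma X^{y\sigma}d^+_{y,-\sigma}\in\Al .
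\]
Since $d_{y\sigma}\xi=\sigma d^+_{y,-\sigma}\Omega$, we have $O'\Omega=O\xi=0$. Applying
(i) again, we get $O'=\sum Y^{y\sigma}d_{y\sigma}$. As $d_{y\sigma}g_y=0$,
\[
O'g_0=\sum_{y,\sigma}Y^{y\sigma}d_{y\sigma}(g_0-g_y).
\]
Write $g_y-g_0$ as a telescoping sum. Then $O$ is a sum of the operators (\ref{Fg}),
multiplied on the left by operators of norm at most $C\|O\|_k\la y\ra^{-10}$, with a
fixed $k$. It remains to use translation invariance and the Schwarz inequality, and to
average over $t$ and $t'$.

\medskip\noindent\textit{Proof of Lemma \ref{l:apriori}.}
We start with the second bound in (\ref{excl}). For $x\in I$, let $\Pi_x$ project onto
the states with no particle of spin $\sigma$ in $I\cap(-\infty,x)$. Then
\[
\E\,(n_{I\sigma}-1)_+=\sum_{x,y\in I,\ x<y}\|\Pi_xc_{x\sigma}c_{y\sigma}\Psi\|^2,
\qquad \sum_{x\in I}\|\Pi_xc_{x\sigma}\Phi\|^2\le\|\Phi\|^2
\]
for every $\Phi$. Express $c_{y\sigma}$ by (\ref{R}) and use $c_{x\sigma}b_x=0$. This
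gives
\[
\|\Pi_xc_{x\sigma}c_{y\sigma}\Psi\|^2\le2\|\Pi_xc_{x\sigma}R_{y\sigma}\Psi\|^2
+C|I|\sum_{z\in I}\|\Pi_xc_{x\sigma}(b_{z+1}-b_z)\Psi\|^2 .
\]
Summing over $x$, then over $y$, and using Lemma \ref{l:ideal}(ii), we obtain the bound.

Now let $|I|\le2\ell$ and $\mathcal E=\ell^2\sum_{x\in I}\bar e_x(\Psi)$. Dividing $I$
into $k\le|I|$ nearly equal parts, we get $\E(n_{I\sigma}-k)_+\le C\mathcal E/k^2$.
Hence $\Prob\{n_{I\sigma}\ge2k\}\le C\mathcal E/k^3$ for all $k\geq1$, and so
\begin{equation}
\E\,n_I^2\le C(1+\mathcal E)^{2/3}.  \label{second}
\end{equation}

For $j\ge0$ put $\Lambda_j=(-(j+1)\ell,-j\ell]\cap\Z$ and
\[
\mathcal E_j=1+\ell^2\sum_{x>-j\ell}e_x(\Psi)+\ell^2\sum_{x\ge1}v_x\,\E\,n_x .
\]
By (\ref{second}), $\E\,n_{\Lambda_i}^2\le C\mathcal E_{j+3}^{2/3}$ for $i\le j+1$. We
bound $\mathcal E_j$ by cutting the system at an empty stretch of $I=\Lambda_{j+1}$.

For a configuration $\eta$ and $y\in I$, let $m_y$ be the distance from $y$ to the
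nearest site that is occupied or lies outside $I$. Put $\rho_y=(m_y-r_0)_+$, and add one
more component $\rho_*=\ell^{1/2}$. Let $\chi=\rho/|\rho|$ be the corresponding unit
vector. Its components depend only on the occupation numbers in $I$. We claim that
\begin{equation}
\ell/|\rho|^2\le C(n_I+1)^2/\ell^2 .  \label{rho}
\end{equation}
If $n_I+1\ge c\ell$, this follows from $|\rho|^2\ge\ell$. If $n_I+1<c\ell$ with $c$
small, then at least half of the sites of $I$ have $\rho_y\ge c'\ell/(n_I+1)$, which
again gives (\ref{rho}).

A hop $\eta\to\eta'$ changes each $\rho_y$ by at most $r_0$. For given $\eta$ and $y$,
at most $C$ hops change $\rho_y$, because the hopping particle must start at a distance
between $m_y$ and $m_y+r_0$ from $y$. Therefore
\[
\sum_{\eta'}|\chi(\eta)-\chi(\eta')|^2\le C\ell/|\rho(\eta)|^2 .
\]
The IMS localization formula now gives
\begin{equation}
\sum_{y\in I\cup\{*\}}\la\chi_y\Psi,(H_L-E_L)\chi_y\Psi\ra
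=-\frac12\sum_y\la\Psi,[\chi_y,[\chi_y,H_L]]\Psi\ra\le C\,\E\frac{\ell}{|\rho|^2}.
\label{ims}
\end{equation}

For $y\in I$, write $H_L$ as $H_{\le y}+H_{>y}$ plus the hops across the cut. These hops
annihilate $\chi_y\Psi$. For the component $*$, we cut at any fixed site of $I$. The
hops then contribute at most $C\|\chi_*\Psi\|^2=C\,\E\,\ell/|\rho|^2$. By the
variational principle, applied to states with no particles to the right of $y$, we have
$H_{\le y}\ge E_L$. Moreover,
\begin{equation}
H_{>y}\ge\sum_{x>-j\ell}Q'_x-C\ell^{-3}+\sum_{x>y}v_xn_x .  \label{right}
\end{equation}
Here $Q'_x$ are self-adjoint, number-conserving approximants of $Q_x$, supported to the
right of $I$, with $\sum_{x>-j\ell}\|Q_x-Q_x'\|\le C\ell^{-3}$. To obtain (\ref{right}),
restrict the inequality $H_0\ge\sum_{x>-j\ell}Q_x$ to the states with no particles in
$(-\infty,y]$.

The $Q_x'$ commute with $\chi$. Combining (\ref{rho})--(\ref{right}) with (\ref{v2}), we
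get
\[
\mathcal E_j\le C\,\E(n_I+1)^2+C(j+2)\sum_{i\le j+1}\E\,n_{\Lambda_i}
\le C(j+2)^2\,\mathcal E_{j+3}^{2/3},
\]
with $C$ independent of $j$ and $L$. For fixed $L$ the sequence $\mathcal E_j$ is
bounded. Iteration therefore yields
\[
\log\mathcal E_j\le\sum_{k\ge0}(2/3)^k\log\big(C(j+3k+2)^2\big).
\]
The right side does not depend on $L$. Together with (\ref{second}), this proves the
lemma.

\medskip\noindent\textit{Proof of Lemma \ref{l:car}.}
Let $\Gamma_+$ denote $\Gamma$ acting on the spin $+$ only. Then
$S=\Gamma_+(\varsigma)$, where $\varsigma=-1$ on $y>0$ and $\varsigma=1$ elsewhere. From
(\ref{B}),
\[
B_0^*=Z^{-1/2}c_+^*(u_0^0)c_-^*(u^0_0)\,S\,\Gamma_+(1+\varkappa),\qquad
\varkappa=\varsigma[\alpha^{1/2},\varsigma]\alpha^{-1/2}.
\]
The entries $\varkappa_{xy}$ decay exponentially in $|x|+|y|$. We have
$\|\Gamma_+(1+\varkappa)\|\le\exp\mathrm{Tr}|\varkappa|$, so by Cauchy's estimate the
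map $\varkappa\mapsto\Gamma_+(1+\varkappa)$ is locally Lipschitz in the trace norm.
Truncating $\varkappa$ shows that $\Gamma_+(1+\varkappa)\in\Al$. Conjugation by $S$
preserves each $\Al_r$. Hence $B_0,B_0^*\in S\Al$.

By averaging over the gauge group, we may choose the approximants of an operator so that
they change the two particle numbers as the operator itself does. Replace $SB_0^*$ by
such an approximant in $\Al_r$. Then $B_0$ and $B_y^*$ anticommute for $|y|>2r$. Thus
$\|\{B_0,B_y^*\}\|$ decays faster than any power of $y$, while the norms
$\|\cdot\|_k$ of this operator grow at most polynomially. Since
$\|X\|_k^2\le C\|X\|\,\|X\|_{2k}$, the family $\{B_0,B_y^*\}$ is rapidly decreasing. In
the same way,
\begin{equation}
S[O,B_y^*]\quad\text{and}\quad S[O,B_y]\quad\text{are rapidly decreasing}  \label{rapid}
\end{equation}
for each $O\in\Al$ that conserves the parity of both particle numbers.

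The bound on $\|B(f)\|$ follows from $\|B(f)\|^2\le\|\{B(f),B^*(f)\}\|$. The operator
$\{B_0,B_y^*\}-\alpha_{0y}^2/Z$ annihilates $\Omega$. By (\ref{T1}), its translates
contribute $O(\ell^{-1/2})$ to $\{B(f),B^*(g)\}\Phi$. The remaining scalar sum tends to
$\la f,g\ra$. This proves (\ref{car}).

Now let $O$ be $T_0(t)$ or $W_{0\sigma}(t)$. We claim that
\begin{equation}
J=\sum_y[O,B_y^*]\in S\Jl,\qquad J'=\sum_y[O,B_y]\in S\Jl .  \label{J}
\end{equation}
First, $J\Omega=Z^{-1/2}O\xi=0$ and $J'\Omega=0$. Next, put
$\mathcal B_r=\sum_{|y|\le r}B_y$. Its norm is $O(r)$, while $O\mathcal B_r^*\Omega$
tends to zero faster than any power of $r$. Therefore
\[
Z^{-1/2}J\xi=\lim_{r\to\infty}O\mathcal B_r^*\mathcal B_r^*\Omega=0,\qquad
Z^{-1/2}J'\xi=\lim_{r\to\infty}O\mathcal B_r\mathcal B_r^*\Omega=0,
\]
because $(\mathcal B_r^*)^2=0$ and $\mathcal B_r\mathcal B_r^*\Omega$ is a multiple of
$\Omega$. This proves (\ref{J}).

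By (\ref{rapid}), we have in norm
\[
[O_x,B^*(f)]=\ell^{-1/2}f(x/\ell)J_x+O(\ell^{-3/2}),\qquad
[n_{x\sigma},B^*(f)]=O(\ell^{-1/2}).
\]
With (\ref{J}) and (\ref{T2}), this gives
\[
\sum_{|x|\le M\ell}\|O_xB^*(f)\Phi\|^2\le C\ell^{-2},\qquad
\sum_{|x|\le M\ell}\|n_{x\sigma}B^*(f)\Phi\|^2\le C .
\]
The constants grow at most polynomially in $t$, so we may integrate against
$dt/\cosh\pi t$. Hence $B^*(f)\Phi$ is tame. The same argument with $J'$ applies to
$B(f)\Phi$.

\medskip\noindent\textit{Proof of Lemma \ref{l:comm}.}
We begin with the trap. Since $B_x^*$ creates two particles, the second bound in
(\ref{v1}) and almost locality give
\[
\Big[\sum_yv_yn_y,B_x^*\Big]=2v_xB_x^*+O(L^{-1}),\qquad |x|\le M\ell .
\]
Use the first bound in (\ref{v1}) and the norm bound of Lemma \ref{l:car}. We find that
$\ell^2[\sum_yv_yn_y,B^*(f)]=DB^*(sf)+o(1)$ in norm. It remains to prove that
\begin{equation}
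\ell^2\la\Phi,[H_0,B^*(f)]\Phi'\ra=-D\la\Phi,B^*(f'')\Phi'\ra+o(1).  \label{kin}
\end{equation}

Put $G^k=\sum_y(y^k/k!)[Q_0,B_y^*]$. These operators lie in $S\Al$ and create one
particle of each spin. By (\ref{sos}), (\ref{rapid}) and Taylor's formula,
\begin{equation}
\ell^2[H_0,B^*(f)]=\sum_{k=0}^2\ell^{3/2-k}\sum_xf^{(k)}(x/\ell)\,G^k_x+O(\ell^{-1/2})
\label{taylor}
\end{equation}
in norm. We treat the three terms in turn.

\smallskip\noindent\textit{The term $k=0$.}
In the notation of (\ref{J}), $\sum_y[O^*O,B_y^*]=O^*J-J'^*O$. Each of $O,J,J'$ obeys
(\ref{T2}). Hence
\[
\sum_{|x|\le M\ell}|\la\Phi,G^0_x\Phi'\ra|=O(\ell^{-2}),
\]
and this term contributes $O(\ell^{-1/2})$.

\smallskip\noindent\textit{The term $k=1$.}
Identify a state of one particle of each spin with a matrix $\phi(x_1,x_2)$. Then
$H_0\phi=h\phi+\phi h-U\,\mathrm{diag}\,\phi$. Since $Q_x\Omega=0$ and $Q_x\xi=0$, we
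have entrywise
\[
Z^{1/2}\sum_xG^1_x\Omega=\sum_{x,y}(y-x)Q_x\xi_y=H_0\phi,\qquad
\phi=\sum_yy\,\xi_y=\alpha^{1/2}\hat x\,\alpha^{1/2},
\]
where $\hat x$ is the position operator. The commutator $[\hat x,\alpha^{1/2}]$ is a
convolution. Hence
\[
h\phi+\phi h=\alpha^{-1/2}\hat x\,\alpha^{1/2}+\alpha^{1/2}\hat x\,\alpha^{-1/2}=2\hat x,
\qquad U\,\mathrm{diag}\,\phi=U\alpha_{00}\hat x=2\hat x .
\]
So the rapidly decaying function $G^1\Omega$ has zero sum along each diagonal of
$\Z^2$. It can therefore be written as $\zeta_1-\zeta$, where $\zeta$ decays rapidly and
$\zeta_1$ is its translate by one site. Put
\[
Y=\sum_{x_1,x_2}\zeta(x_1,x_2)c^*_{x_1+}c^*_{x_2-}\,S,\qquad G'=G^1-Y_1+Y_0 .
\]
Then $G'\Omega=0$. By Lemma \ref{l:ideal}(i), $G'=\sum SX^{y\sigma}c_{y\sigma}$. After
averaging over the gauge group, we may assume that each $X^{y\sigma}$ raises the number
of particles by three. Then $(SX^{y\sigma})^*\in S\Jl$. Applying (\ref{T2}) to $\Phi$
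and (\ref{T1}) to $\Phi'$, we obtain
\[
\sum_{|x|\le M\ell}|\la\Phi,G'_x\Phi'\ra|=O(\ell^{-1}).
\]
Thus $G'$ contributes $O(\ell^{-1/2})$. Summation by parts turns the rest of the term
$k=1$ into $-\ell^{-1/2}\sum_xf''(x/\ell)Y_x+O(\ell^{-1/2})$.

\smallskip\noindent\textit{The term $k=2$.}
We are left with $\ell^{-1/2}\sum_xf''(x/\ell)G_x$, where $G=G^2-Y$. We have
$G^*\Omega=0$, and $G^*\xi$ is a multiple of $\Omega$. By (\ref{Bxi}) there is a number
$\kappa$ such that $(G-\kappa B_0^*)^*\in S\Jl$. By (\ref{T2}), replacing $G$ by
$\kappa B_0^*$ costs $O(\ell^{-1})$. This proves (\ref{kin}) with $\kappa$ in place of
$-D$, where $\kappa$ does not depend on $f,\Phi,\Phi'$.

To find $\kappa$, take $\Phi'=\Omega$ and $\Phi=B^*(f)\Omega$. Then
$\ell^2\la\Phi,H_0\Phi\ra\to-\kappa\|f'\|^2$. On the other hand, with $u=u_0^0$,
\[
\la\xi_x,H_0\xi_y\ra=2\alpha_{00}\delta_{xy}-U\sum_zu(z-x)^2u(z-y)^2 .
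\]
The function $u$ is even, and $\sum_zu(z)^2=\alpha_{00}=2/U$. So the symbol of this
convolution is
\[
2\alpha_{00}-U\Big(\sum_zu(z)^2\cos pz\Big)^2=2p^2\sum_zz^2u(z)^2+O(p^4)
=DZp^2+O(p^4),
\]
where we used Parseval's identity and (\ref{ell}). Hence
$\ell^2\la\Phi,H_0\Phi\ra\to D\|f'\|^2$, and $\kappa=-D$. This completes the proof.

\end{document}
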